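\documentclass[reqno]{article}
\usepackage{amssymb,amsmath,amsthm,enumitem}

\setlist{nolistsep}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{question}{Question}
\newtheorem{example}[theorem]{Example}

\newcommand{\card}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\Aone}{\widetilde{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Ftwo}{\mathbb{F}_2}
\newcommand{\SUPP}{\mathsf{supp}}
\newcommand{\WT}{\mathsf{wt}}

\title{Primitive group algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
An algebra is primitive if it has a faithful simple module.
We prove that the Banach algebra $\ell^1(G)$ of a nontrivial countable group $G$
is primitive exactly when all nontrivial conjugacy classes of $G$ are infinite.
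The method also shows that every ultraprime Banach algebra is semisimple,
and primitive if it is separable.
In addition, we prove that the group ring of a countable $C^*$-simple group
is primitive over every field.
\end{abstract}


\section{Introduction}

An algebra is \emph{primitive} if it acts faithfully on a simple left module.
Simplicity is meant in the algebraic sense, even for Banach algebras.
A nontrivial group is \emph{ICC} if every element other than the identity
has infinitely many conjugates.
Since finite conjugacy classes produce central elements,
a nontrivial group $G$ must be ICC for the convolution algebra $\ell^1(G)$ to be primitive.

For countable groups, this necessary condition characterizes primitivity of
the reduced $C^*$-algebra~\cite{Dixmier,Murphy}.
The corresponding problem for $\ell^1(G)$ has, to our knowledge,
been solved only for special families,
notably free groups and free products~\cite{Chaudhry,McGregor}.
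We solve it for all countable groups:
If $G$ is countable and ICC then $\ell^1(G)$ is primitive,
and even has an isometric representation on a simple Banach module
(Theorem~\ref{th:main}).

Our starting point is the device with which Pachl and Stepr\={a}ns~\cite[\S4]{PachlSteprans}
construct ultrafilters that determine the topological centre of $\beta G$.
For a finite subset $F$ of an ICC group, Neumann's covering theorem
supplies an element $g$ such that the products $sgt$, $s,t\in F$,
are distinct and lie outside $F$.
One then chooses a sequence of such elements, each separating everything built before it.
Closely related elements occur in the work of Willis~\cite{Willis} on ultraprime group algebras,
of Frisch et al~\cite{Frisch} on Poisson boundaries,
and of Omland~\cite{Omland} on hermitian groups.
We use the sequence to make a resolvent blow up.

Up to a constant factor, the argument needs only the norm inequality that defines
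the \emph{ultraprime} algebras of Mathieu~\cite{MathieuQ}.
It shows that every ultraprime Banach algebra is semisimple (Theorem~\ref{th:semisimple}),
which answers a question going back to Mathieu's work,
and that every separable one is primitive (Corollary~\ref{cor:ultraprime}).
Prime $C^*$-algebras are ultraprime~\cite{MathieuE},
so the latter result extends Dixmier's theorem~\cite{Dixmier}
that separable prime $C^*$-algebras are primitive.

Separating elements also apply to the group ring $KG$ over a field $K$.
Primitivity of $KG$ was established by Formanek and Snider~\cite{FormanekSnider}
for certain locally finite groups, by Formanek~\cite{Formanek} for free products,
and later for other groups with free subgroups~\cite{AlexanderNishinaka}.
Recently Flores~\cite{Flores} proved it, over every field, for the countable groups that contain
a non-abelian free subgroup and have Ozawa's property PHP,
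which implies $C^*$-simplicity~\cite{Ozawa}.
We prove it for all countable $C^*$-simple groups, with or without free subgroups
(Theorem~\ref{th:ring}).
For $KG$ this is only a sufficient condition; we do not obtain a characterization.

Primitivity should be distinguished from the existence of a faithful
topologically irreducible $*$-representation,
which $\ell^1(G)$ inherits from the reduced $C^*$-algebra.
The usual passage from such representations to simple modules
requires $\ell^1(G)$ to be hermitian,
and by Omland's theorem~\cite{Omland} that fails for every ICC group.


\section{Preliminaries}
    \label{sec:prelim}

Banach algebras are complex and nonzero, and need not have an identity.
Write $\Aone:=\CC 1\oplus A$, with the norm $\norm{\lambda 1+a}=\card{\lambda}+\norm{a}$.
The new identity $1$ is adjoined even when $A$ already has one.
Inverses, the spectrum $\sigma(a)$ and the spectral radius $r(a)$ refer to $\Aone$.
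For $a\in A$ put
\[
\rho(a):=\sup\{ r(xa) \mid x\in A,\ \norm{x}\leq 1\}.
\]
Clearly $\rho(a)\leq\norm{a}$.
The algebra $A$ is \emph{semisimple} if its Jacobson radical is zero.
It is \emph{ultraprime} if there is $\kappa>0$ such that
\begin{equation}
\label{eq:ultra}
\sup\{ \norm{ayb} \mid y\in A,\ \norm{y}\leq 1\} \geq \kappa\norm{a}\norm{b}
\end{equation}
for all $a,b\in A$, and \emph{ultrasemiprime}~\cite{AraMathieu}
if this is required only when $a=b$.

Modules are left modules.
An $A$-module $V$ is \emph{simple} if $AV\neq 0$ and
its only submodules, closed or not, are $0$ and $V$.
When $V$ is a Banach module, $\norm{a}_V$ denotes the operator norm of $v\mapsto av$.

We use the following standard facts about Banach algebras.

\begin{lemma}
    \label{lem:prelim}
Let $A$ be a Banach algebra and $a,b\in A$.
\begin{enumerate}[label=({\roman*})]
\item\label{pre:radius}
$r(ab)=r(ba)$, and $\rho(a)=0$ when $a$ is in the Jacobson radical.
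\item\label{pre:open}
The left invertible elements of $\Aone$ form an open set.
\item\label{pre:max}
Every maximal left ideal of $\Aone$ is closed, and its distance from $1$ is $1$.
\item\label{pre:centre}
If $A$ is primitive then its centre has dimension at most one.
\item\label{pre:approx}
If $r(b)=1\in\sigma(b)$ then $\inf\{\norm{(1-b)u} \mid u\in A,\ \norm{u}=1\}=0$.
In particular, $1-b$ is not left invertible.
\end{enumerate}
\end{lemma}

\begin{proof}
For \ref{pre:radius} to \ref{pre:centre} see~\cite{BonsallDuncan}.
In \ref{pre:approx}, take real $\lambda_n>1$ converging to $1$,
and let $u_n\in\Aone$ be $(\lambda_n-b)^{-1}$ divided by its norm.
These norms tend to infinity, so $(1-b)u_n\to 0$ and $\norm{bu_n}\to 1$.
The elements $bu_n/\norm{bu_n}$ of $A$ are as required.
\end{proof}

The identity of a group $G$ is $e_G$.
Elements of $\ell^1(G)$ and of $KG$ are functions on $G$, multiplied by convolution,
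and $g\in G$ is identified with the point mass at $g$.
The support of a function $a$ is $\SUPP(a)$.

The next lemma is a restatement of~\cite[Cor.~4.4]{PachlSteprans}.
We include its proof, which rests on the theorem of B.H.~Neumann~\cite{Neumann} that
no group is covered by finitely many cosets of subgroups of infinite index.

\begin{lemma}
    \label{lem:separation}
Let $F$ be a finite subset of an ICC group $G$.
There is $g\in G$ such that $(s,t)\mapsto sgt$ is injective on $F\times F$
and $FgF\cap F=\emptyset$.
\end{lemma}

\begin{proof}
If $sgt=s'gt'$ and $(s,t)\neq(s',t')$ then $y:=(s')^{-1}s\neq e_G$
and $g^{-1}yg=t't^{-1}$.
For fixed $s,t,s',t'$ the solutions $g$, if any, form a coset of the centralizer of $y$,
which has infinite index.
The elements $g$ with $FgF\cap F\neq\emptyset$ form the finite set $F^{-1}FF^{-1}$,
a finite union of cosets of the trivial subgroup.
By Neumann's theorem some $g$ avoids all these cosets.
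\end{proof}

For $b\in\CC G$ let $\norm{b}_{\mathrm{red}}$ be the norm of left convolution by $b$
on $\ell^2(G)$.
It equals the norm of right convolution, so
$\norm{\xi b}_2\leq\norm{b}_{\mathrm{red}}\norm{\xi}_2$ for $\xi\in\ell^2(G)$.
A nontrivial group is \emph{$C^*$-simple} if the completion of $\CC G$ in this norm is
a simple algebra.
In section~\ref{sec:rings} we use the following characterization,
due to Haagerup~\cite{Haagerup} and Kennedy~\cite{Kennedy}.

\begin{theorem}
    \label{th:powers}
A nontrivial group $G$ is $C^*$-simple if and only if for every finite
$F\subseteq G\setminus\{e_G\}$ and every $\varepsilon>0$
there are $m\geq 1$ and $g_1,\dots,g_m\in G$ such that
\[
\Bigl\lVert \sum_{j=1}^m g_j t g_j^{-1} \Bigr\rVert_{\mathrm{red}} \leq \varepsilon m
\quad\text{for all}\quad t\in F .
\]
\end{theorem}

Such a group is ICC, because if $t$ has only $l$ conjugates then
the sum above has $\ell^2$ norm at least $m/\sqrt{l}$.


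\section{Sufficient condition}
    \label{sec:suff}

This section deals with general Banach algebras.
We first bound $\rho$ from below, and then use the bound to construct a simple module.

\begin{lemma}
    \label{lem:blowup}
Let $A$ be a Banach algebra, $\tau>0$ and $\theta>1$.
Assume that for every $q\in A$ with $\norm{q}=1$ there is $h\in A$ with $\norm{h}\leq\tau$
such that either $1-hq$ is not invertible or $\norm{q(1-hq)^{-1}}\geq\theta$.
Then
\[
\rho(w)\geq\frac{\theta-1}{\tau\theta}\,\norm{w}
\quad\text{for all}\quad w\in A .
\]
\end{lemma}

\begin{proof}
We may assume $\norm{w}=1$.
Put $R:=\tau\theta/(\theta-1)=\sum_{n\geq 0}\tau\theta^{-n}$.
It is enough to find $x\in A$ such that $\norm{x}\leq R$ and $1-xw$ is not invertible,
for then $r(xw)\geq 1$ and $\rho(w)\geq 1/R$.

Suppose there is no such $x$.
Then $Q(x):=w(1-xw)^{-1}$ defines a continuous mapping from the closed ball
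of radius $R$ in $A$ into $A$.
When $x$ and $x+h$ are in that ball, we have
\[
1-(x+h)w=(1-hQ(x))(1-xw).
\]
Hence $1-hQ(x)$ is invertible, and
\begin{equation}
\label{eq:step}
Q(x+h)=Q(x)\,(1-hQ(x))^{-1}.
\end{equation}

We construct $x_n\in A$ such that $x_0=0$ and
\[
\norm{Q(x_n)}\geq\theta^n ,\qquad \norm{x_{n+1}-x_n}\leq\tau\theta^{-n}.
\]
Note that $Q(x_0)=w$.
Given $x_n$, take $h$ from the assumption for $q:=Q(x_n)/\norm{Q(x_n)}$, and put
$x_{n+1}:=x_n+h/\norm{Q(x_n)}$.
Then $\norm{x_{n+1}-x_n}\leq\tau\theta^{-n}$, so $\norm{x_{n+1}}\leq R$.
By the preceding paragraph $1-hq$ is invertible, and (\ref{eq:step}) gives
\[
\norm{Q(x_{n+1})}=\norm{Q(x_n)}\,\norm{q(1-hq)^{-1}}\geq\theta^{n+1}.
\]
The sequence $x_n$ converges in the ball while $Q(x_n)$ is unbounded,
which contradicts the continuity of $Q$.
\end{proof}

\begin{theorem}
    \label{th:semisimple}
Let $A$ be an ultrasemiprime Banach algebra with constant $\kappa$.
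Then $\rho(w)\geq\kappa\norm{w}/4$ for all $w\in A$.
In particular, $A$ is semisimple.
\end{theorem}

\begin{proof}
Fix $\kappa'$ with $0<\kappa'<\kappa$.
We verify the assumption of Lemma~\ref{lem:blowup} with $\tau=2/\kappa'$ and $\theta=2$.

Take $q\in A$ with $\norm{q}=1$,
and $y\in A$ with $\norm{y}\leq 1$ and $\norm{qyq}\geq\kappa'$.
If $1-zyq$ is not invertible for some $z\in\CC$ with $\card{z}\leq\tau$, let $h:=zy$.
Otherwise $f(z):=q(1-zyq)^{-1}$ is holomorphic in a neighbourhood of the disc
$\card{z}\leq\tau$, and $f'(0)=qyq$.
By Cauchy's estimate there is $z$ with $\card{z}=\tau$ and
$\norm{f(z)}\geq\tau\kappa'=2$.
Again let $h:=zy$.

Lemma~\ref{lem:blowup} yields $\rho(w)\geq\kappa'\norm{w}/4$, and we let $\kappa'\to\kappa$.
The radical is zero by~\ref{lem:prelim}\ref{pre:radius}.
\end{proof}

Conversely, an inequality $\rho(w)\geq\gamma\norm{w}$ for all $w$ makes $A$ ultrasemiprime
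with constant $\gamma^2$, because $r(xw)^2\leq\norm{wxw}$ when $\norm{x}\leq 1$.

The next proof is modelled on the use of nested idempotents by
Formanek and Snider~\cite{FormanekSnider}.
In place of idempotents we have elements that are only approximately nested,
and an infinite product removes the error.

\begin{theorem}
    \label{th:suff}
Let $A$ be a separable ultraprime Banach algebra with constant~$\kappa$,
and let $\gamma>0$ be such that $\rho(w)\geq\gamma\norm{w}$ for all $w\in A$.
Then there is a simple Banach $A$-module $V$ such that
\[
\kappa\gamma\norm{a}\leq\norm{a}_V\leq\norm{a}
\quad\text{for all}\quad a\in A .
\]
\end{theorem}

\begin{proof}
Put $c:=\kappa\gamma$ and $C:=1+2/c$, and take numbers $c_n\in(c/2,c)$ converging to~$c$.
Let $a_0,a_1,\dots$ list a countable dense subset of the unit sphere of $A$,
with every element repeated infinitely often.
We construct $b_n,s_n,t_n\in A$ such that
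\begin{align}
\label{eq:b1}
& b_n=s_n a_n t_n \quad\text{and}\quad \norm{s_n}\norm{t_n}\leq 1/c_n , \\
\label{eq:b2}
& r(b_n)=1\in\sigma(b_n) , \\
\label{eq:b3}
& \norm{(1-b_{n-1})b_n}\leq (2C)^{-n} \quad\text{when}\quad n\geq 1 .
\end{align}
At step $n$ choose $u\in A$ with $\norm{u}=1$, arbitrarily if $n=0$, and otherwise so that
\[
\norm{(1-b_{n-1})u}\leq (c/2)(2C)^{-n}.
\]
That is possible by~\ref{lem:prelim}\ref{pre:approx}.
The two assumptions on $A$ provide $y$ and then $x$, both of norm at most $1$,
for which $r(uya_nx)=r(xuya_n)>c_n$.
Let $\lambda\in\sigma(uya_nx)$ have maximal modulus, and put
$s_n:=uy$, $t_n:=\lambda^{-1}x$ and $b_n:=s_na_nt_n$.
As $\card{\lambda}>c_n>c/2$, conditions (\ref{eq:b1}) to (\ref{eq:b3}) hold.

For $j\leq n$ define
\[
p_{jn}:=(1-b_j)(1-b_{j+1})\cdots(1-b_n)\in\Aone .
\]
Each factor has norm at most $C$ by (\ref{eq:b1}).
Therefore (\ref{eq:b3}) gives, for $n>j$,
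\[
\norm{p_{jn}-p_{j,n-1}}=\norm{p_{j,n-1}b_n}\leq C^{n-1-j}(2C)^{-n}\leq 2^{-n}.
\]
Thus $p_j:=\lim_n p_{jn}$ exists, and
\begin{equation}
\label{eq:p}
\norm{p_j-(1-b_j)}\leq 2^{-j}, \qquad p_j=(1-b_j)p_{j+1}.
\end{equation}
By (\ref{eq:b2}) and~\ref{lem:prelim}\ref{pre:approx}, $1-b_n$ is not left invertible.
Hence neither is its left multiple $p_{jn}$,
and by~\ref{lem:prelim}\ref{pre:open} neither is $p_j$.
So the left ideals $\Aone p_j$ do not contain $1$,
and by (\ref{eq:p}) they increase with $j$.
Let $M$ be a maximal left ideal of $\Aone$ that contains all of them.

Put $V:=\Aone/M$ with the quotient norm, and $v:=1+M$.
By~\ref{lem:prelim}\ref{pre:max}, $V$ is a Banach module and $\norm{v}=1$.
Clearly $\norm{a}_V\leq\norm{a}$ for $a\in A$.
As $p_j\in M$, from (\ref{eq:p}) we get $\norm{v-b_jv}\leq 2^{-j}$,
and then from (\ref{eq:b1})
\[
1-2^{-j}\leq\norm{b_jv}\leq\norm{a_j}_V/c_j .
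\]
Every $a\in A$ with $\norm{a}=1$ is the limit of a subsequence of $a_j$,
hence $\norm{a}_V\geq c$.
In particular $AV\neq 0$.
The $A$-submodules of $V$ are its $\Aone$-submodules, so $V$ is simple.
\end{proof}

\begin{corollary}
    \label{cor:ultraprime}
Every separable ultraprime Banach algebra is primitive.
\end{corollary}

\begin{proof}
By Theorem~\ref{th:semisimple}, Theorem~\ref{th:suff} applies with $\gamma=\kappa/4$.
\end{proof}


\section{Countable groups}
    \label{sec:countable}

For $\ell^1(G)$, separating elements allow us to take $\kappa=\gamma=1$
in Theorem~\ref{th:suff}.
The case $c=0$ of the next lemma says that $\ell^1(G)$ is ultraprime,
a fact due to Willis~\cite{Willis}.

\begin{lemma}
    \label{lem:additive}
If $G$ is an ICC group and $a,b,c\in\ell^1(G)$ then
\[
\sup_{g\in G}\,\norm{c+agb}=\norm{c}+\norm{a}\norm{b}.
\]
\end{lemma}

\begin{proof}
The inequality $\leq$ is clear.
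Both sides are continuous in $(a,b,c)$, so we may assume that $a,b,c$ are supported
in a finite set $F$.
Take $g$ from Lemma~\ref{lem:separation}.
Then $c+agb$ agrees with $c$ on $F$, and takes the values $a(s)b(t)$ at the distinct points
$sgt\notin F$, $s,t\in F$.
Its norm is therefore $\norm{c}+\norm{a}\norm{b}$.
\end{proof}

\begin{theorem}
    \label{th:radius}
If $G$ is an ICC group then $\rho(w)=\norm{w}$ for every $w\in\ell^1(G)$.
\end{theorem}

\begin{proof}
Fix $\tau$ with $0<\tau<1/3$, and put $\theta:=1+\tau-3\tau^2>1$.
Take $q\in\ell^1(G)$ with $\norm{q}=1$.
By Lemma~\ref{lem:additive} there is $g\in G$ such that
$\norm{q+\tau qgq}\geq 1+\tau-\tau^2$.
For $h:=\tau g$ we have
\[
q(1-hq)^{-1}=q+\tau qgq+\sum_{n\geq 2}\tau^n q(gq)^n ,
\]
and the last sum has norm at most $2\tau^2$.
Hence $\norm{q(1-hq)^{-1}}\geq\theta$.
Lemma~\ref{lem:blowup} gives $\rho(w)\geq(1-3\tau)\norm{w}/\theta$.
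Now let $\tau\to 0$.
\end{proof}

Theorem~\ref{th:radius} is a sharp quantitative form of Omland's theorem~\cite{Omland}
that $\ell^1(G)$ is not hermitian for ICC groups.
Indeed, in a hermitian group algebra $\rho(w)$ is at most the norm of $w$ in $C^*(G)$.

\begin{theorem}
    \label{th:main}
For a nontrivial countable group $G$ the following are equivalent:
\begin{enumerate}[label=({\roman*})]
\item\label{main:icc}
$G$ is ICC.
\item\label{main:iso}
There is a simple Banach $\ell^1(G)$-module $V$ such that
$\norm{a}_V=\norm{a}$ for every $a\in\ell^1(G)$.
\item\label{main:prim}
$\ell^1(G)$ is primitive.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume \ref{main:icc}.
By Lemma~\ref{lem:additive} and Theorem~\ref{th:radius},
the separable algebra $\ell^1(G)$ satisfies the assumptions of Theorem~\ref{th:suff}
with $\kappa=\gamma=1$.
That gives \ref{main:iso}, which plainly implies \ref{main:prim}.

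If $G$ has a finite conjugacy class other than $\{e_G\}$ then
the sum of that class and $e_G$ are linearly independent central elements of $\ell^1(G)$.
So \ref{main:prim} implies \ref{main:icc} by~\ref{lem:prelim}\ref{pre:centre}.
\end{proof}


\section{Group rings}
    \label{sec:rings}

The limits used in section~\ref{sec:suff} are not available in a group ring.
We replace the norm by the size of the support, and a single separating element
by a finite list from Theorem~\ref{th:powers}, which separates on average
for all finite sets at once.

Throughout this section $K$ is a field, $k$ is its prime field, and $R:=kG$.
An element $\xi$ of the free module $R^n$ is a finitely supported function $G\to k^n$,
and we write $\WT(\xi):=\card{\SUPP(\xi)}$.
We begin with a well-known reduction to the prime field.

\begin{lemma}
    \label{lem:descent}
If $G$ is ICC then every nonzero ideal $I$ of $KG$ contains a nonzero element of $R$.
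\end{lemma}

\begin{proof}
Choose a nonzero $b=\sum_{i=1}^l\lambda_i a_i\in I$, with $a_i\in R$ and
$\lambda_i\in K$ linearly independent over $k$, so that $l$ is as small as possible.
Then $a_1\neq 0$.
For $g\in G$ the element
\[
a_1gb-bga_1=\sum_{i=2}^l\lambda_i(a_1ga_i-a_iga_1)
\]
of $I$ is zero by minimality.
Hence $a_1ga_i=a_iga_1$ for all $i$.
Take $g$ from Lemma~\ref{lem:separation} for $F:=\bigcup_i\SUPP(a_i)$.
Comparing the values at $sgt$ we get $a_1(s)a_i(t)=a_i(s)a_1(t)$ for $s,t\in F$.
So every $a_i$ is a scalar multiple of $a_1$, hence so is $b$, and $a_1\in I$.
\end{proof}

\begin{lemma}
    \label{lem:average}
Let $G$ be $C^*$-simple and $a\in R\setminus\{0\}$.
There are $g_1,\dots,g_m\in G$ such that
$\max_j\WT(\xi g_ja)\geq\WT(\xi)/2$ for all $n\geq 1$ and $\xi\in R^n$.
\end{lemma}

\begin{proof}
Right translations preserve $\WT$, so we may assume $a(e_G)\neq 0$.
Put $F:=\SUPP(a)\setminus\{e_G\}$.
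If $F=\emptyset$ there is nothing to prove.
Otherwise take $g_1,\dots,g_m$ from Theorem~\ref{th:powers} with $\varepsilon=1/(2\card{F})$.

Let $E:=\SUPP(\xi)$, and let $1_E\in\ell^2(G)$ be its characteristic function.
Then
\[
\sum_{t\in F}\sum_{j=1}^m\card{E\cap Eg_jtg_j^{-1}}
=\sum_{t\in F}\Bigl\langle 1_E\sum_{j=1}^m g_jtg_j^{-1},\,1_E\Bigr\rangle
\leq m\card{E}/2 .
\]
Hence there is $j$ such that at least half of the elements $x\in E$ lie outside
$\bigcup_{t\in F}Eg_jtg_j^{-1}$.
For these $x$ the value of $\xi g_ja$ at $xg_j$ is $\xi(x)a(e_G)\neq 0$.
\end{proof}

Bartholdi~\cite{Bartholdi} proved that over the group ring of a non-amenable group
some free module of finite rank embeds in one of smaller rank.
We need an embedding that also enlarges supports.
The construction follows the pattern of expander codes~\cite{SipserSpielman}.

\begin{lemma}
    \label{lem:code}
Let $G$ be $C^*$-simple and $J$ a countable set.
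There are $n\geq 1$ and $R$-linear mappings $\Phi_j\colon R^n\to R^n$, $j\in J$, such that
\begin{equation}
\label{eq:expand}
\WT\Bigl(\sum_{j\in J}\Phi_j(\xi_j)\Bigr)\geq 2\sum_{j\in J}\WT(\xi_j)
\end{equation}
whenever $\xi_j\in R^n$ and all but finitely many $\xi_j$ are zero.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{th:powers} to one element $t\neq e_G$ and $\varepsilon=1/8$.
Let $d$ be the number of terms in the resulting sum, and list each term eight times.
This gives $s_1,\dots,s_{8d}\in G$ with $\norm{\sum_i s_i}_{\mathrm{red}}\leq d$.
Let $k'$ be a finite extension of $k$ that contains distinct elements
$\alpha_1,\dots,\alpha_{8d}$.
Any $d$ of the Vandermonde vectors
$v_i:=(1,\alpha_i,\dots,\alpha_i^{d-1})$ are linearly independent over $k'$.

Put $n:=d\,[k':k]$.
As vector spaces over $k$, identify $k^n$ with $(k')^d$,
and $k^{2n}$ with the polynomials over $k'$ of degree less than $2d$.
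An element of $R^n\oplus R^n$ is then a finitely supported family
$P=(P_x)_{x\in G}$ of such polynomials.
Define $T\colon R^n\oplus R^n\to R^n$ by
\begin{equation}
\label{eq:T}
(TP)(y):=\sum_{i=1}^{8d}P_{ys_i^{-1}}(\alpha_i)\,v_i , \qquad y\in G .
\end{equation}
This mapping is $k$-linear and commutes with left translations, so it is $R$-linear.

Let $E:=\SUPP(P)$, and let $\nu(y)$ be the number of pairs
$(x,i)\in E\times\{1,\dots,8d\}$ with $xs_i=y$.
Then $\nu=1_E\sum_i s_i$, hence $\sum_y\nu(y)^2\leq d^2\card{E}$.
Call such a pair $(x,i)$ \emph{good} if $P_x(\alpha_i)\neq 0$ and $\nu(xs_i)\leq d$.
Of the $8d\card{E}$ pairs, at most $2d\card{E}$ fail the first condition,
and the number that fail the second is
\[
\sum_{\nu(y)>d}\nu(y)\leq\frac1d\sum_y\nu(y)^2\leq d\card{E}.
\]
So there are at least $5d\card{E}$ good pairs.
If $(x,i)$ is good and $y=xs_i$ then the sum in (\ref{eq:T})
has at least one and at most $d$ nonzero terms, hence $(TP)(y)\neq 0$.
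Each $y$ comes from at most $d$ good pairs.
Thus $\WT(TP)\geq 5\card{E}$, and in particular
\[
\WT(T(\xi,\eta))\geq 2\WT(\xi)+2\WT(\eta)
\quad\text{for}\quad \xi,\eta\in R^n .
\]

We may assume $J=\{0,1,2,\dots\}$.
Put $\Phi_0(\xi):=T(\xi,0)$ and $\Phi_{j+1}(\xi):=T(0,\Phi_j(\xi))$.
Then
\[
\sum_{j=0}^l\Phi_j(\xi_j)=T\Bigl(\xi_0,\sum_{j=0}^{l-1}\Phi_j(\xi_{j+1})\Bigr),
\]
and (\ref{eq:expand}) follows by induction on $l$.
\end{proof}

As in~\cite{Formanek}, the simple module will come from a proper submodule of a free module
that is comaximal with every nonzero ideal.

\begin{theorem}
    \label{th:ring}
If $G$ is a countable $C^*$-simple group then $KG$ is primitive for every field $K$.
\end{theorem}

\begin{proof}
The ring $R$ is countable.
For each nonzero $a\in R$ take $g_{a1},\dots,g_{am_a}$ from Lemma~\ref{lem:average}.
Apply Lemma~\ref{lem:code} to the set $J$ consisting of all pairs $(a,j)$, $1\leq j\leq m_a$,
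and one further index $\ast$.
Define $R$-linear mappings $B_a\colon R^n\to R^n$ and a submodule $L\subseteq R^n$ by
\[
B_a(\xi):=\sum_{j=1}^{m_a}\Phi_{(a,j)}(\xi g_{aj}a),
\qquad
L:=\sum_{a\neq 0}\{\xi-B_a(\xi)\mid\xi\in R^n\}.
\]

Take a nonzero $\eta\in R^n$. We claim that $\Phi_\ast(\eta)\notin L$.
Otherwise there are $\xi_a\in R^n$, almost all zero, such that
$\sum_a\xi_a=\Phi_\ast(\eta)+\sum_a B_a(\xi_a)$.
From (\ref{eq:expand}) and Lemma~\ref{lem:average} we get
\[
\sum_a\WT(\xi_a)
\geq 2\WT(\eta)+2\sum_{a,j}\WT(\xi_a g_{aj}a)
\geq 2\WT(\eta)+\sum_a\WT(\xi_a),
\]
which is impossible.

Thus $W:=R^n/L$ is a nonzero finitely generated module.
Let $I_a$ be the ideal of $R$ generated by $a\neq 0$.
We have $\xi g_{aj}a\in I_aR^n$, hence $B_a(\xi)\in I_aR^n$ by linearity.
Since $\xi$ and $B_a(\xi)$ have the same image in $W$, it follows that $I_aW=W$.

The $KG$-module $K\otimes_k W$ is nonzero and finitely generated,
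so it has a simple quotient $V$.
Then $I_aV=V$, and therefore $aV\neq 0$, for every nonzero $a\in R$.
As $G$ is ICC, the annihilator of $V$ in $KG$ is zero by Lemma~\ref{lem:descent}.
\end{proof}


\section{Examples}

Theorem~\ref{th:main} requires no free subgroups and no form of non-amenability.
It applies, for instance, to the group of finitely supported permutations of a countably
infinite set, and to the metabelian ICC groups in~\cite[Ex.~5.2]{PachlSteprans}.
The following examples concern the scope of the other results.

\begin{example}
    \label{ex:burnside}
\emph{Free Burnside groups.}

Let $G$ be the free Burnside group with finitely many, and at least two, generators
and of sufficiently large odd exponent.
Olshanskii and Osin~\cite{OlshanskiiOsin} prove that $G$ is $C^*$-simple.
By Theorem~\ref{th:ring}, $KG$ is primitive for every field $K$,
including those whose characteristic divides the exponent.
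Being a torsion group, $G$ is not covered by the criteria that require a free subgroup.
\end{example}

\begin{example}
    \label{ex:modular}
\emph{A non-amenable ICC group with a non-primitive group ring.}

Let $p$ be a prime, $Q$ a countably infinite elementary abelian $p$-group,
and $P$ the restricted wreath product of the cyclic group of order $p$ by $Q$.
Write elements of $P$ as $(f,q)$, with $f$ a finitely supported function on $Q$.
If $f\neq 0$ then $(f,q)$ has infinitely many conjugates under $Q$.
If $f=0$ and $q\neq e_Q$ then it has infinitely many conjugates under the base group.
So $P$ is ICC, and so is its direct product $G:=P\times\Ftwo$ with the free group of rank two.
Hence $\ell^1(G)$ is primitive.

Now let $K$ have characteristic $p$.
As $P$ is a locally finite $p$-group, every finite subset of the augmentation ideal of $KP$
lies in a nilpotent subalgebra.
Since $\Ftwo$ commutes with $P$, that ideal generates a nonzero nil ideal of $KG$,
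and $KG$ is not primitive.
Thus Theorem~\ref{th:ring} does not extend to all countable non-amenable ICC groups.
\end{example}

\begin{example}
    \label{ex:sharp}
\emph{The assumptions in section~\ref{sec:suff}.}

Weaver~\cite{Weaver} constructs a prime $C^*$-algebra that is not primitive.
It is ultraprime by~\cite{MathieuE},
so Corollary~\ref{cor:ultraprime} needs separability.
The disc algebra is separable, prime and semisimple,
but it is not primitive by~\ref{lem:prelim}\ref{pre:centre}.
So the uniform constant in (\ref{eq:ultra}) is needed as well.
\end{example}


\section{Open problems}

The obstruction in Example~\ref{ex:modular} disappears in characteristic zero,
and a gap remains between Theorems~\ref{th:main} and~\ref{th:ring}.
\begin{question}
Is $\CC G$ primitive for every countable ICC group $G$?
\end{question}

Theorem~\ref{th:radius} holds for ICC groups of any cardinality.
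Countability enters only through the recursion in Theorem~\ref{th:suff}.
\begin{question}
For which uncountable ICC groups $G$ is $\ell^1(G)$ primitive?
\end{question}

Finally, the factor $1/4$ in Theorem~\ref{th:semisimple} is not needed for
the algebras in Theorem~\ref{th:radius}.
\begin{question}
Does every separable Banach algebra that is ultraprime with constant $1$
have an isometric representation on a simple Banach module?
\end{question}


\end{document}
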